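\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\def\cA{\mathcal A}\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bC{\mathbb C}\def\bN{\mathbb N}
\def\O{\Omega}\def\o{\omega}\def\D{\Delta}\def\th{\vartheta}\def\eps{\varepsilon}
\def\sf{\mathsf f}\def\sg{\mathsf g}\def\tr{\operatorname{tr}}
\def\ev#1{\langle #1\rangle}

\begin{document}
\begin{center}
{\Large\bf Modular Covariance and the Type of the\\[6pt]
Half-Chain Algebra in Quantum Spin Chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract:}
We first prove a Bisognano--Wichmann theorem for quantum spin chains. The states
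considered come from planar vertex models which are reflection positive in the
axes and the diagonals and have no residual entropy. Solvability is not assumed.
The modular conjugation of a half-chain is the lattice reflection, so that Haag
duality holds, and the fourth root of the modular operator is the quarter turn.
On excitations of long wavelength and bounded modular energy, the modular group
acts asymptotically as the Lorentz boosts.

We then deduce that the half-chain algebra is the hyperfinite factor of type
III$_1$ whenever suitable correlations persist at large scales. This determines
the type for the ground state of the spin-$\frac12$ Heisenberg antiferromagnet and
for the critical three- and four-state Potts models.}

\tableofcontents

\section{Introduction}

A quantum spin chain has no Lorentz symmetry. Near a critical point it is
nevertheless described very successfully by relativistic quantum field theory.
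One much used consequence of that description concerns entanglement: the logarithm
of the reduced density matrix of a half-chain is taken to be $-2\pi$ times the
generator of the boosts. For free fermions this can be examined by computation.
For interacting critical chains it has remained an ansatz.

The aim of this paper is to prove a form of this statement, and to use it to
identify the von Neumann algebra of a half-chain. We begin by recalling the two
questions and the idea from algebraic quantum field theory on which our answer
rests. The results are listed in Sec.~1.5.

\subsection{General Setting}
Let $\o$ be a state of an infinite chain, with GNS vector $\O$, and let $\cM$ be
the von Neumann algebra generated by the right half-chain. {\it Haag duality}
means that the left half-chain generates the commutant $\cM'$. In general there is
no reduced density matrix. Its role is taken by the modular operator $\D$ of
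$(\cM,\O)$, and $-\log\D$ is the difference of the entanglement Hamiltonians of
the two halves.

\subsection{Modular Groups and Boosts}
For a wedge algebra of a Wightman theory, $\D^{i\tau}$ is a boost of rapidity
$2\pi\tau$ \cite{BW}. Borchers \cite{Bor} obtained the corresponding commutation
relations with the translations from the spectrum condition and the half-sided
action of the translations on the algebra.

On the lattice, the formal counterpart of $\D^{1/4}$ is Baxter's corner transfer
matrix \cite{Bax}. In gapped integrable chains its logarithm is identified with a
lattice boost by means of the Yang--Baxter equation \cite{PKL,Tha}. The continuum
limit has been computed for free fermions \cite{ETP}. Otherwise the lattice
Bisognano--Wichmann property rests on numerical evidence \cite{GMCD}; see the
review \cite{DEFV}.

\subsection{The Type of the Half-Chain Algebra}
For a pure, translation invariant state, $\cM$ is of type I or of type III
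\cite{KMSW}. Matsui \cite{Mat} excluded type I for $SU(2)$-invariant states with
half-odd-integer spin. These results leave open the subtype III$_\lambda$,
$0\le\lambda\le1$.

The subtype has an operational meaning. Given Haag duality, type III$_1$ says that
every state of the bipartite system embezzles entanglement \cite{LSWW}. Van Luijk,
Stottmeister and Wilming \cite{LSW} proved type III$_1$ for critical free fermions
and the spin chains equivalent to them. As far as we know, no interacting critical
chain has been treated, not even the Heisenberg antiferromagnet.

\subsection{Symmetry from Orthogonal Reflections}
Guido, Longo, Roberts and Verch \cite{GLRV} showed that modular theory can replace
spacetime symmetries which the background lacks. In their Chapter 5, Lorentz
invariance is replaced by reflections, implemented by modular conjugations, in two
orthogonal wedges related by a quarter turn. In their Chapter 4, a half-sided
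modular inclusion on a horizon produces symmetries that are not isometries of the
spacetime.

A square lattice is also a background without boosts, and it has orthogonal
half-planes, their reflections and the quarter turn. We show that these few
symmetries are again enough. In \cite{GLRV} the geometric action of the modular
objects is a hypothesis; here it has to be derived.

\subsection{Description of Contents}
Chapter 2 lists the assumptions and proves a lattice spectrum condition.

In Chapter 3 we show that the modular conjugation is the reflection
(Theorem \ref{J}) and that $\D^{1/4}$ is the quarter turn (Theorem \ref{quarter}).
The link between reflection positivity and purification goes back to Woronowicz
\cite{Wor}. Haag duality for general translation invariant pure states is
discussed in \cite{KMSW2}, and its relation to reflection positivity in two space
dimensions in \cite{NPW}. Our proof uses neither and proceeds through the
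vanishing of the entropy density.

Chapter 4 proves modular covariance at long wavelengths (Theorem \ref{BWthm}). The
last step is a Liouville argument modelled on Florig's proof \cite{Flo} of
Borchers' theorem. Reflection positivity in axes and diagonals, together with
complex rotation angles, has recently been used to prove rotation invariance of
classical correlation functions \cite{Qiu,Rot3}; see also the discussion in
\cite{Rot2}. For planar random-cluster models, rotation invariance was first
obtained by other means in \cite{DKKMO}. We share the use of the two families of
mirrors with \cite{Qiu,Rot3}, but our statements concern the modular operator of
the quantum chain, and we use none of these results.

Chapter 5 deduces type III$_1$ (Theorem \ref{type}), following the strategy of
Driessler \cite{Dri} and Fredenhagen \cite{Fre} in field theory.

Chapter 6 verifies the assumptions in examples. In particular:
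\begin{quote}\it
The ground states of the spin-$\frac12$ Heisenberg antiferromagnet on rings of
length $L\in4\bN$ converge to a pure state which satisfies Haag duality. Its
half-chain algebra is the hyperfinite factor of type {\rm III}$_1$.
\end{quote}

\section{Vertex Models with Mirror Symmetry}

\subsection{Generalities}
Points of the plane are written $(t,s)$. We use the square lattice with vertices
$(\bZ+\frac12)^2$, so that the origin is the centre of a face. Each vertex carries
the same tensor $w\in(\bR^d)^{\otimes4}$, with one leg on each adjacent half-edge.
We assume:
\begin{itemize}
\item[(I)] {\it Symmetry:} $w$ is invariant under the symmetries of the square.
\end{itemize}

The sites of the chain are the edges crossing the line $t=0$, each carrying
$V=\bC^d$. Let $\cA$ be the algebra of local observables, and $\cA_R,\cA_L$ the
subalgebras for $s>0$ and $s<0$. Let $\Phi$ be the shift to the right, and $j$ the
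reflection $s\mapsto-s$ combined with complex conjugation of matrix entries.

Contracting a periodic row of even length $L$ gives a real symmetric transfer
matrix $T_L$ on $V^{\otimes L}$. Put $\lambda_L=\|T_L\|$. By means of the
reflection we regard vectors in $V^{\otimes L}$ as operators $X$ on
$V^{\otimes L/2}$. Then $a\in\cA_R$ acts by $X\mapsto aX$, and $j(a)$ by
$X\mapsto Xa^*$.
\begin{itemize}
\item[(II)] {\it Ground states:} For $L\in4\bN$ there is a real, translation
invariant unit vector $\psi_L$, positive as an operator, with
$T_L\psi_L=\lambda_L\psi_L$.
\end{itemize}

An {\it insertion} is an element of the algebraic tensor product $\cF$ of copies
of ${\rm End}\,V$, one for each half-edge, acting on the corresponding leg of $w$.
We write $\cF(X)$ for the insertions attached to vertices in the region $X$.
Lattice symmetries permute the half-edges, and reflections in addition conjugate
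the entries. Let $\tau_x$ be the translation by $x\in\bZ^2$, and put
$$R(t,s)=(s,-t),\qquad \th(t,s)=(-t,s),\qquad \th'(t,s)=(t,-s),\qquad
\th_d=\th R=R^{-1}\th .$$
Thus $\th_d$ is the reflection in the line $t+s=0$, and $R$ maps the quadrant
$Q_+=\{t,s>0\}$ onto $Q_-=\{t>0>s\}$.

Define $\ev F_L$ by contracting, between two copies of $\psi_L$, a block of rows
containing $F$, and dividing by $\lambda_L$ for each row.
\begin{itemize}
\item[(III)] {\it Quarter turn and diagonal positivity:} The limit
$\ev F=\lim_L\ev F_L$ exists and satisfies $\ev{RF}=\ev F$. Moreover
$\ev{\th_dF\cdot F}\ge0$ for $F\in\cF(t+s>0)$.
\item[(IV)] {\it Clustering:} $\ev{F\cdot\tau_{(n,0)}G}\to\ev F\ev G$ as
$n\to\infty$.
\end{itemize}

For even $M,L$ we have $\tr T_L^M=\tr T_M^L$, whence
$\lambda_M^L\le d^L\lambda_L^M$. Therefore $\sf=\lim L^{-1}\log\lambda_L$ exists,
and
$$\sg(M):=\log\lambda_M-M\sf=\lim_{L}L^{-1}\log\tr(T_L/\lambda_L)^M$$
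is non-negative and non-increasing in even $M$.
\begin{itemize}
\item[(V)] {\it No residual entropy:} $\sg(M)\to0$ as $M\to\infty$.
\end{itemize}
Assumptions (I--V) are in force until the end of Chapter 5.

The form $([F],[G])=\ev{\th F\cdot G}$ on $\cF(t>0)$ is a limit of scalar products
in $V^{\otimes L}$. It defines a Hilbert space $\cH$ with vacuum $\O=[1]$. The
translations $\tau_{(1,0)}$ and $\tau_{(0,1)}$ induce a self-adjoint contraction
$T$ and a unitary $U$, which commute. We write
$$T(t,s)=T^tU^s,\qquad N=TU,\qquad |T|=e^{-H},\qquad U^2=e^{2iP},$$
with $0\le H\le\infty$ and $-\pi/2<P\le\pi/2$.

For $a\in\cA$ let $F_a$ be $a$ placed on the lower legs of the row $t=\frac12$.
Then $a[F]=[F_aF]$ is a $*$-representation of $\cA$. The state of the chain is
$\o(a)=\ev{F_a}=\lim(\psi_L,a\psi_L)$, and its GNS space is
$\cH_0=\overline{\cA\O}$.

\subsection{The Spectrum Condition}
\begin{Prop}\label{spec}
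$|\sin P|\le\sinh H$.
\end{Prop}
\begin{proof}
By (III), the form $\ev{\th_dF\cdot G}$ on $\cF(t+s>0)$ defines a second Hilbert
space. On it $\tau_{(-1,1)}$ is unitary and $\tau_{(1,1)}$ is a symmetric operator
$D$. For large $n$, a matrix element of $D^n$ between insertions is a matrix
element of $T^{n-n_0}U^n$ between fixed vectors of $\cH$, so it is bounded in $n$.
Iterating the Schwarz inequality gives $\|D\|\le1$.

Let $\xi=[F]$. Choose $l$ so large that $\tau_{(l,l)}F$ lies in $t+s>0$ and
$\tau_{(-l,-l)}\th F$ lies in $t+s<0$. For $\mu,\nu\ge0$,
$$(N^\mu\xi,N^{2l+\nu}\xi)
=\ev{\tau_{(-\mu,\mu)}\tau_{(-l,-l)}\th F\cdot\tau_{(\nu,\nu)}\tau_{(l,l)}F}.$$
This is a matrix element of $D^\nu$ between vectors whose norms do not depend on
$\mu$. Hence, if $c(z)=\sum c_\nu z^\nu$ is holomorphic near the closed unit disc,
$$\|N^{2l}c(N)\xi\|^2\le C\,\sup_{[-1,1]}|c|\;\sum_\nu|c_\nu| .$$

Take $c(z)=\big(\frac{1-\rho z}{1+\rho z}\big)^{\pm ik}$ with $0<\rho<1$. Then
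$|c|=1$ on $[-1,1]$, and $\sum|c_\nu|\le e^{k\pi/2}/(1-\rho)$ by Cauchy's
estimates. Letting $k\to\infty$ shows that
$|\arg\frac{1-\rho z}{1+\rho z}|\le\pi/4$ on the spectrum of $N$. Letting
$\rho\to1$ gives $2|{\rm Im}\,z|\le1-|z|^2$ there, which is the claim.
\end{proof}

Let $E$ be the spectral projection of $H$ for $[0,\frac12]$. On $E\cH$ we have
\begin{equation}\label{cone}
|P|\le H+H^3 .
\end{equation}
In particular the spectrum of $U^2$ on $E\cH$ lies in a proper arc. By Runge's
theorem, each of $U^{\pm2}E$ is a norm limit of polynomials in the other.

\section{Geometric Action of the Modular Objects}

\subsection{The Entropy Density}
Let $\rho_k$ be the density matrix of $\o$ on $k$ consecutive sites and $S_k$ its
entropy.

\begin{Lemma}\label{entropy}
$S_{k+1}-S_k\to0$.
\end{Lemma}
\begin{proof}
By strong subadditivity the differences decrease to $\lim S_k/k$, so it suffices
to show that this limit vanishes.

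Let $B_k^{\alpha\beta}$ be the operator on $V^{\otimes k}$ given by a block of $D$
rows and $k$ columns, with its side legs fixed to
$\alpha,\beta\in\{1,\dots,d\}^D$. Reading the contraction sideways, we see that
$\tr(B_k^{\alpha\beta*}B_k^{\alpha\beta})^m$ is a matrix entry of $T_{2Dm}^k$.
Taking $m=1$ and $m\to\infty$ gives
$$\|B_k^{\alpha\beta}\|_2^2\le e^{2\sf Dk+\sg(2D)k},\qquad
\|B_k^{\alpha\beta}\|\le e^{\sf Dk}.$$

Let $Q$ project onto the span of the left singular vectors of all the
$B_k^{\alpha\beta}$ with singular value at least $\eps d^{-2D}e^{\sf Dk}$. Its
rank is at most $\eps^{-2}d^{6D}e^{\sg(2D)k}$. Now
$$\psi_L=\lambda_L^{-D}\sum_{\alpha,\beta}
(B_k^{\alpha\beta}\otimes B_{L-k}^{\beta\alpha})\psi_L,\qquad
\lambda_L\ge e^{\sf L},$$
so that $\|(1-Q)\psi_L\|\le\eps$. Hence
$S_k\le\log2+\log{\rm rank}\,Q+\eps^2k\log d$. This gives
$\lim S_k/k\le\sg(2D)+\eps^2\log d$, and (V) applies.
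\end{proof}

\subsection{The Reflection}
For a density matrix $\rho$ on $X\otimes Y$ and an operator $a$ on $X$, put
$q_\rho(a)=\tr(\rho^{1/2}a^*\rho^{1/2}a)$. We use three finite dimensional facts.
\begin{itemize}
\item[(a)] $q_\rho(a)$ does not decrease when a channel is applied to $Y$
\cite{Uhl}.
\item[(b)] $|q_\rho(a)-q_\sigma(a)|\le2\|a\|^2\|\rho-\sigma\|_1^{1/2}$, by the
Powers--St{\o}rmer inequality.
\item[(c)] For every state $\rho_{XYZ}$ there is a channel $\mathcal R$ from $Y$
to $YZ$ with $\|\rho_{XYZ}-\mathcal R\rho_{XY}\|_1\le2I(X:Z|Y)^{1/2}$, where $I$
is the conditional mutual information \cite{FR}.
\end{itemize}

\begin{Thm}\label{J}
On $\cH_0$, the algebra $\cM=\cA_R''$ is a factor in standard form, $\O$ lies in
the natural cone, and the modular conjugation is $Ja\O=j(a)\O$, $a\in\cA$. In
particular $\cM'=\cA_L''$ and $\o$ is pure.
\end{Thm}
\begin{proof}
Let $a\in\cA_R$ act on the first $m$ sites, denoted by $X$. Let $Y$ consist of the
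next $k-m$ sites, and $Z$ of the rest of the right half of the ring. By (II),
$\psi_L$ is the square root of the density matrix $\varrho_L$ of $XYZ$. Hence
$(\psi_L,aj(a)\psi_L)=q_{\varrho_L}(a)$.

Let $Y'$ consist of the $k-m$ sites to the left of $X$. Purity of $\psi_L$ and
strong subadditivity give
$$I(X:Z|Y)=S(X|Y)+S(X|\text{left half})\le S(X|Y)+S(X|Y').$$
As $L\to\infty$ the right side tends to $2(S_k-S_{k-m})$, which is small for large
$k$ by Lemma \ref{entropy}. Apply (a) both to the partial trace over $Z$ and to
the channel of (c), and use (b). This yields
\begin{equation}\label{polar}
\o(aj(a))=\lim_kq_{\rho_k}(a).
\end{equation}

Now let $\cM_1$ be the von Neumann algebra generated by $\cA_R$ in the GNS
representation of $\o|\cA_R$. Take it in standard form, with conjugation $J_1$,
and let $\xi$ be the vector of $\o$ in the natural cone. The variational formula
of Pusz and Woronowicz \cite{PW} reads
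$$(\xi,aJ_1aJ_1\xi)=\frac1\pi\int_0^\infty\inf_{x\in\cM_1}
\big\{\o\big((a-x)^*(a-x)\big)+u^{-1}\o(xx^*)\big\}\,\frac{du}{\sqrt u}.$$
The same formula, with $x$ restricted to the first $k$ sites, gives
$q_{\rho_k}(a)$. By Kaplansky's theorem and monotone convergence, the limit in
\eqref{polar} is therefore $(\xi,aJ_1aJ_1\xi)$.

Polarization gives $\o(aj(b))=(\xi,aJ_1bJ_1\xi)$ for $a,b\in\cA_R$. The support of
$\o$ in $\cM_1$ has central support $1$, so $\xi$ is cyclic for
$\cM_1\vee\cM_1'$. This identifies $\cH_0$ with the standard form.

It remains to see that $\cM$ is a factor. For $a,y\in\cA_R$, (III) gives
$$\o\big(j(a)\Phi^n(y)\big)=([RF_a],T^n[RF_y]),\qquad\|[RF_y]\|\le\|y\| .$$
By (IV), $T^n$ tends strongly to the projection onto $\O$. Hence, for each
$b\in\cA$, $\o(by)-\o(b)\o(y)\to0$ uniformly for $y$ in the unit ball of
$\Phi^n(\cA_R)$. A central element of $\cM$ lies in every $\Phi^n(\cA_R)''$, so it
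is a scalar.
\end{proof}

\subsection{The Quarter Turn}
We do not assume that $\o$ is faithful on $\cM$. Let $e\in\cM$ be its support and
$e'=JeJ$, so that $e'\cH_0=\overline{\cA_R\O}$ and $e\cH_0=\overline{\cA_L\O}$.
Put
$$\cN=e\cM e,\qquad\cK=ee'\cH_0 .$$
Let $\D$ be the modular operator of $(\cN,\O)$ on $\cK$, extended by zero to
$e'\cH_0$. Then $\cA_R\O$ is a core for $\D^{1/2}$, and
$\D^{1/2}a\O=e'j(a^*)\O$.

By (III), the reflection $\th'$ is positive as well. Its Schwarz inequality gives,
for $G\in\cF(s>0)$ and $y\in\cA_L$,
\begin{equation}\label{CS}
|\ev{G\cdot F_y}|^2\le\ev{\th'G\cdot G}\,\o(yj(y))
\le\ev{\th'G\cdot G}\,\|y\O\|\,\|y^*\O\| .
\end{equation}

\begin{Thm}\label{quarter}
$\D^{1/4}a\O=[RF_a]$ for $a\in\cA_R$.
\end{Thm}
\begin{proof}
Let $\cH_\pm$ be the closure of $[\cF(Q_\pm)]$ and $P_+$ the projection onto
$\cH_+$. For $F,G\in\cF(Q_+)$ we have $([G],[RF])=\ev{\th_dG\cdot F}$. This form
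is positive, hence hermitian:
\begin{equation}\label{sym}
([G],[RF])=([RG],[F]).
\end{equation}
So $[F]\mapsto P_+[RF]$ is a well defined positive symmetric operator on $\cH_+$.
Let $A$ be its Friedrichs extension.

We claim that
\begin{equation}\label{Pplus}
P_+\xi=e'\xi,\qquad\xi\in e\cH_0 .
\end{equation}
Since $e'\cH_0\subset\cH_+$, it suffices to show that $(1-e')y\O\perp\cH_+$ for
$y\in\cA_L$. Choose a bounded sequence $y_i\in\cA_L$ tending $*$-strongly on
$\cH_0$ to $(1-e')y$. Then $y_i^*\O\to0$. So \eqref{CS} with $G=\th F$ gives
$([F],y_i\O)\to0$ for every $F\in\cF(Q_+)$, as required.

The insertion $RF_a$ sits on the edges crossing the positive $t$-axis, on their
halves in $Q_-$. Moving it to the other halves and transposing does not change the
contraction. Thus $[RF_a]=[F']$ with $F'\in\cF(Q_+)$, and $RF'=F_{j(a^*)}$. Hence
$$Aa\O=[RF_a],\qquad A^2a\O=P_+j(a^*)\O=\D^{1/2}a\O .$$
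So $A^2$ extends $\D^{1/2}$, which is self-adjoint on $e'\cH_0$. This subspace
therefore reduces $A^2$, and $A=\D^{1/4}$ on it.
\end{proof}

\begin{Cor}\label{pair}
Let $x=(t,s)\in\bN^2$ and $F\in\cF((0,t)\times(0,s))$. Suppose that
$B[G]=[F\cdot\tau_xG]$ and $B'[G]=[RF\cdot\tau_{Rx}G]$ define bounded operators on
$\cH$. Then
$$(\D^{1/4}\xi,B\zeta)=(\xi,B'\D^{1/4}\zeta),\qquad
\xi,\zeta\in{\rm dom}\,\D^{1/4}.$$
\end{Cor}
\begin{proof}
On the core $\cA_R\O$ this is \eqref{sym} combined with Theorem \ref{quarter}.
\end{proof}

The next lemma shows that the low energy states of the chain lie in the support of
$\D$.

\begin{Lemma}\label{low}
$\cL:=E\cH_0$ is a closed subspace of $\cK$ which reduces $T$ and $U$.
\end{Lemma}
\begin{proof}
Let $p$ be the projection onto $\cK$; it commutes with $A$. For $a\in\cA_R$ and
$t,s\ge0$ put $\chi=T^tU^sa\O$. Then
$$A\chi=P_+U^{-t}[RF_{\Phi^s(a)}].$$
The vector $[RF_{\Phi^s(a)}]$ lies in $\cK$, and $U^{-t}$ preserves $e\cH_0$. So
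$A\chi\in\cK$ by \eqref{Pplus}. It follows that $(1-p)\chi\in\ker A$. Hence
$(1-p)\chi$ is orthogonal to $[RF]$ for all $F\in\cF(Q_+)$, that is, to $\cH_-$.

Now let $\zeta=T^kEb\O$ with $b\in\cA$ and $k\ge0$. The operator $E$ is a strong
limit of polynomials in $T$, and $U^{2l}b\O\in\cA_R\O$ for large $l$. By the
remark after \eqref{cone}, $\zeta$ lies in the closed span of the vectors $\chi$.
The mirror image of this argument shows that $\zeta\in\cH_-$. Thus
$(1-p)\zeta\perp\zeta$, so $\zeta\in\cK\subset\cH_0$. The assertions follow.
\end{proof}

\section{Modular Covariance at Long Wavelengths}

\subsection{Statement}
From now on $\D$ is restricted to $\cK$. For a function $f$ on $\bR^2$ let $f_n$
be the operator equal to $f(nH,nP)$ on $\cL$ and to zero on $\cL^\perp$. The
boosts are
$$\Lambda_v(h,k)=(h\cosh v-k\sinh v,\;k\cosh v-h\sinh v).$$

Let $\Pi_\kappa$ be the spectral projection of $\log\D$ for $[-\kappa,\kappa]$. A
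bounded sequence $\xi_n\in\cK$ is {\it tight} if
$$\lim_{\kappa\to\infty}\limsup_n\|(1-\Pi_\kappa)\xi_n\|=0.$$
We write $X_n\sim Y_n$ if $\|(X_n-Y_n)\xi_n\|\to0$ for every tight sequence. The
model itself may depend on $n$, so that near-critical scaling is included.

If $m$ is even and $F$ is supported in $|t|,|s|<m$, put
$$I_F^m[G]=[\tau_{(m,0)}F\cdot\tau_{(2m,0)}G],\qquad
f_nFg_n:=f_ne^{mH}I_F^me^{mH}g_n .$$
The second expression does not depend on $m$. For $F=F_a$ it equals $f_nag_n$.

A {\it scaling field of order $\gamma$} is a sequence of insertions $F_n$,
supported within distance $o(n)$ of the origin, such that
$$\limsup_n\|I^{m}_{R^iF_n}\|\le C\eps^{-\gamma},\qquad
m=2\lceil\eps n/2\rceil,$$
for all $0<\eps\le1$ and $i=0,1,2,3$. This is a polynomial energy bound on the
renormalized observable.

\begin{Thm}\label{BWthm}
Let $\tau\in\bR$ and write $f^\tau=f\circ\Lambda_{2\pi\tau}$.
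\begin{itemize}
\item[(i)] For $f\in C_0(\bR^2)$, the operators $f_n$ preserve tightness, and
$$\D^{i\tau}f_n\D^{-i\tau}\sim f^\tau_n .$$
\item[(ii)] Let $F_n$ be a scaling field of order $\gamma$. Suppose either that
$\gamma<1$, or that $RF_n=F_n$ and $\gamma<4$. Then, for $f,g\in C_c(\bR^2)$,
$$\D^{i\tau}\,f_nF_ng_n\,\D^{-i\tau}\sim f^\tau_nF_ng^\tau_n .$$
\end{itemize}
\end{Thm}

Multiplying $f$ by a plane wave and $g$ by its conjugate places the field at a
point $nx$ of Minkowski space. Statement (ii) then says that the modular group
moves the field along the boost orbit of $x$.

\subsection{Proof of the Theorem}
By \eqref{cone}, replacing $P$ by ${\rm sgn}(P)\min(|P|,H)$ in the definition of
$f_n$ changes the operators in the theorem by $o(1)$ in norm. We make this
replacement. Then only the values of $f$ on the cone $V_+=\{|k|\le h\}$ matter.

For $x=(t,s)\in\bC^2$ put $e_x(h,k)=e^{-th+isk}$. This function is bounded by $1$
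on $V_+$ if ${\rm Re}\,t\ge|{\rm Im}\,s|$. If $x$ is real with $t>0$, and
$x_n\in2\bZ^2$ with $x_n/n\to x$, then \eqref{cone} and Lemma \ref{low} give
\begin{equation}\label{approx}
\|pT(x_n)-(e_x)_n\|\to0,\qquad\|T(x_n)p-(e_x)_n\|\to0 .
\end{equation}
Let $R_\alpha(t,s)=(t\cos\alpha+s\sin\alpha,\;s\cos\alpha-t\sin\alpha)$. Then
$R_{\pi/2}=R$, and $e_{R_{iv}x}=e_x\circ\Lambda_v$.

Fix $x\in Q_+$. Choose $0<\delta<1$ so small that both coordinates of $R_ux$
exceed $\delta$ for $|u|\le\delta$, and that the first coordinate $t_u$ exceeds
$\delta$ for $-\delta\le u\le\pi/2+\delta$. On the strip
$\Sigma=\{-\delta<{\rm Re}\,\alpha<\pi/2+\delta\}$ consider the holomorphic
functions
$$B_n^i(\alpha)=(e_{R_\alpha x})_n\,R^iF_n\,(e_{R_\alpha x})_n,\qquad
i\in\bZ/4\bZ .$$
If $\alpha=u+iv$ and $R_\alpha x=(t,s)$, then
${\rm Re}\,t-|{\rm Im}\,s|=t_ue^{-|v|}$. Using the energy bound with
$\eps=\delta e^{-v_0}/2$, we get
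\begin{equation}\label{growth}
\limsup_n\ \sup_{|v|\le v_0}\|B_n^i(\alpha)\|\le C'e^{\gamma v_0}.
\end{equation}

For real $|u|<\delta$, choose $x_n\in2\bZ^2$ with $x_n/n\to R_ux$, and take
$\eps=\delta/2$. Apply Corollary \ref{pair} to the insertion $\tau_{x_n}R^iF_n$
and the shift $2x_n$. The resulting operators are
$$B=T(x_n-(m,0))\,I^m_{R^iF_n}\,T(x_n-(m,0))$$
and the analogous $B'$ formed with $Rx_n$ and $R^{i+1}F_n$. Their norms are bounded
in $n$, and by \eqref{approx},
\begin{equation}\label{close}
\|pBp-B_n^i(u)\|\to0,\qquad\|pB'p-B_n^{i+1}(u+\pi/2)\|\to0 .
\end{equation}

\medskip\noindent{\it Step 1: periodicity.}
Let $\xi_n,\zeta_n\in\Pi_\kappa\cK$ be bounded sequences, and put
$$h_n^i(\alpha)=(\xi_n,\,\D^{-\alpha/2\pi}\Pi_\kappa B_n^i(\alpha)
\D^{\alpha/2\pi}\zeta_n).$$
By \eqref{growth} and Montel's theorem, every subsequence has a further
subsequence along which the $h_n^i$ converge to holomorphic functions $h^i$ on
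$\Sigma$. These satisfy $|h^i(u+iv)|\le C''e^{\gamma|v|}$.

By Corollary \ref{pair} and \eqref{close}, $h^{i+1}(u+\pi/2)=h^i(u)$ for
$|u|<\delta$. So $h^0$ extends to an entire function of period $2\pi$, and of
period $\pi/2$ if $RF_n=F_n$. In either case the growth bound forces all
non-constant Fourier coefficients to vanish. Thus $h^0$ is constant. Taking
$\alpha=2\pi i\tau$, we obtain
\begin{equation}\label{weak}
\big(\xi_n,\,[\D^{-i\tau}B_n^0(2\pi i\tau)\D^{i\tau}-B_n^0(0)]\,\zeta_n\big)\to0 .
\end{equation}

\medskip\noindent{\it Step 2: tightness.}
We show that $B_n^0(\alpha)\zeta_n$ is tight for each $\alpha\in\Sigma$. It
suffices to prove that $(\chi_n,B_n^0(\alpha)\zeta_n)\to0$ whenever the $\chi_n$
are unit vectors with spectral support in $\log\D\ge k_n$, or in $\log\D\le-k_n$,
where $k_n\to\infty$.

In the first case, Corollary \ref{pair} gives
$|(\chi_n,B\zeta_n)|\le Ce^{(\kappa-k_n)/4}$. In the second, it gives the same
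bound for $|(\chi_n,B'\zeta_n)|$. By \eqref{close}, the holomorphic functions
$(\chi_n,B_n^0(\cdot)\zeta_n)$ therefore tend to zero on a real interval around
$0$, respectively around $\pi/2$. By \eqref{growth} and Vitali's theorem they tend
to zero on $\Sigma$.

Hence the $B_n^0(\alpha)$ preserve tightness, and \eqref{weak} improves to
\begin{equation}\label{strong}
\D^{i\tau}B_n^0(0)\D^{-i\tau}\sim B_n^0(2\pi i\tau).
\end{equation}

\medskip\noindent{\it Step 3: general functions.}
The sequence $F_n=1$ is a scaling field of order $0$. For it, \eqref{strong} is
(i) with $f=e_{2x}$. The functions $e_{2x}$, $x\in Q_+$, span a dense subspace of
$C_0(V_+)$. Indeed, a measure annihilating them has a Fourier--Laplace transform
which vanishes on an open set. Since (i) is stable under linear combinations and
uniform limits, it holds for all $f$.

For (ii), write $f=\tilde fe_x$ and $g=\tilde ge_x$ with
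$\tilde f,\tilde g\in C_c(\bR^2)$. Then
$f_nF_ng_n=\tilde f_nB_n^0(0)\tilde g_n$. All factors are bounded in $n$ and
preserve tightness, so we may multiply the relations (i) and \eqref{strong}.
\hfill$\Box$

\bigskip\noindent{\bf Remarks Concluding Chapter 4}\\[4pt]
In the continuum, the modular energy of an excitation is of the order of its
energy times its distance from the cut. Tightness thus corresponds to excitations
of wavelength $n$ at distance $O(n)$ from the cut. The theorem needs neither the
existence of a scaling limit nor scale invariance. It gives no rate of convergence,
and it does not assert that the entanglement Hamiltonian is a sum of
nearest-neighbour terms.

\section{The Type of the Half-Chain Algebra}

In this chapter the model is fixed. To exclude states of finite correlation length
we need one more assumption. For $F\in\cF(Q_+)$ put
$$\|F\|_4^4=\ev{F\cdot\th F\cdot\th'F\cdot\th\th'F},\qquad
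\Gamma_F(m)=\ev{\th_dF\cdot\tau_{(m,m)}F}=([RF],N^m[F]).$$
The Schwarz inequalities for $\th$ and $\th'$ show that $\|[F]\|$ and $\|[RF]\|$
are at most $\|F\|_4$.
\begin{itemize}
\item[(VI)] {\it Persistent correlations:} There are an integer $K>1$ and, for an
infinite set of even $n$, observables $a_n\in\cA_R$ such that
$F_n=\tau_{(n,0)}F_{a_n}$ satisfies
$$\sup_n\|F_n\|_4<\infty,\qquad\inf_n|\Gamma_{F_n}(n)-\Gamma_{F_n}(Kn)|>0 .$$
\end{itemize}

\begin{Thm}\label{type}
Under assumptions {\rm(I--VI)}, $\cM$ is the hyperfinite factor of type
{\rm III}$_1$.
\end{Thm}

The proof requires two lemmas. The first replaces the $a_n$ by bounded
observables.

\begin{Lemma}\label{bounded}
There are a bounded sequence $x_n\in\cA_R$ and a function $f\in C_c(\bR^2)$ with
the following properties. The support of $f$ lies in one of the two sets
$\{|h\pm k|\ge c\}$ for some $c>0$, and $\xi_n=\D^{1/4}\Phi^n(x_n)\O$ satisfies
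$\limsup\|f_n\xi_n\|>0$.
\end{Lemma}
\begin{proof}
Let $\zeta_n$ be the projection of $[F_n]$ onto $\cH_0$, and let $\o_n$ be its
vector functional on $\cM'$. For positive $y\in\cA_L$, \eqref{CS} with
$G=\th F_n\cdot F_n$ gives
$$\o_n(y)\le\|F_n\|_4^2\,(\|y\|\,\o(y))^{1/2}\le\eps\|y\|+\lambda\,\o(y).$$
Here $\eps>0$ is arbitrary, and $\lambda$ depends on $\eps$ but not on $n$. The
inequality extends to positive $y\in\cM'$. Hence $\o_n\le\lambda\o+\nu$, where
$\nu=(\o_n-\lambda\o)_+$ has norm at most $\eps$.

Represent $\nu$ by a vector $\chi\in\cH_0$. The map
$y(\sqrt\lambda\,\O\oplus\chi)\mapsto y\zeta_n$ is a contraction intertwining
$\cM'$. Therefore $\zeta_n=\sqrt\lambda\,x'\O+x''\chi$ with contractions
$x',x''\in\cM$. By Kaplansky's theorem there is $x_n\in\cA_R$ with
$$\|x_n\|\le\sqrt\lambda,\qquad\|\zeta_n-x_n\O\|\le2\sqrt\eps .$$

Put $D_n=N^n-N^{Kn}$. By Lemma \ref{low}, $E[F_n]\in\cH_0$, and so
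$\|D_n([F_n]-\zeta_n)\|\to0$. For small $\eps$, (VI) therefore shows that
$$([RF_n],D_nx_n\O)=([F_n],D_n^*\D^{1/4}x_n\O)$$
stays away from zero; the equality is \eqref{sym}. Hence
$\|D_n^*\D^{1/4}x_n\O\|$ stays away from zero.

Outside $E\cH$ the operator $D_n$ is exponentially small. On $E\cH$ it is a fixed
function of $(nH,nP)$, which vanishes at $0$ and at infinity in the cone
$|k|\le2h$. So a fixed compact subset of this cone, not containing $0$, carries a
non-vanishing part of the spectral measure of $\D^{1/4}x_n\O$. The same holds for
$\xi_n=T^n\D^{1/4}x_n\O$. A partition of unity now gives $f$.
\end{proof}

We have $\|\D^{\pm1/4}\xi_n\|\le\|x_n\|$, so the sequence $\xi_n$ is tight. Pass to
a subsequence along which $\|f_n\xi_n\|\ge c'>0$ and the spectral measures of
$\log\D$ in the vectors $\xi_n$ converge weakly to a measure $\mu$.

\begin{Lemma}\label{Connes}
For every faithful normal state $\varphi$ on $\cN$, the spectrum of
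$\log\D_\varphi$ contains the support of $\mu$.
\end{Lemma}
\begin{proof}
Put $y_n=\Phi^n(x_n)$, and for $x\in\cM$ write
$$\|x\|_\natural=\|\D^{1/4}exe\O\|\le(\|x\O\|\,\|x^*\O\|)^{1/2}.$$
If $b$ tends to $0$ $*$-strongly in a bounded subset of $\cM$, this inequality
shows that $\|[b,y_n]\|_\natural\to0$ uniformly in $n$. As $y_n$ eventually
commutes with each local observable, we get $\|[a,y_n]\|_\natural\to0$ for all
$a\in\cM$. Hence $\|[a,ey_ne]\|_\natural\to0$ for $a\in\cN$.

Let $\sigma$ be the modular group of $(\cN,\O)$, and put
$$z_n=\int e^{-\tau^2}\sigma_\tau(ey_ne)\,d\tau .$$
For each $w\in\bC$, the sequence $\sigma_w(z_n)$ is bounded. By dominated
convergence it satisfies $\|[a,\sigma_w(z_n)]\|_\natural\to0$ for $a\in\cN$. If
$a$ is entire for $\sigma$, it follows that
$$\|[a,z_n]\O\|=\|[\sigma_{i/4}(a),\sigma_{i/4}(z_n)]\|_\natural\to0 .$$
Uniform analyticity gives $\|bz_n\O\|\le C\|b\O\|$ for $b\in\cN$. So
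$[a,z_n]\to0$ strongly for all $a\in\cN$, and the same holds for
$\sigma_\tau(z_n)$.

This has two consequences. First, the modular group of $\varphi$ differs from
$\sigma$ by inner automorphisms, so
$\sigma^\varphi_\tau(z_n)-\sigma_\tau(z_n)\to0$ strongly. Second, every weak
cluster point of $z_n^*\sigma_\tau(z_n)$ is central in the factor $\cN$, hence a
scalar. Therefore
$$\lim_n\varphi\big(z_n^*\sigma_\tau^\varphi(z_n)\big)
=\lim_n\o\big(z_n^*\sigma_\tau(z_n)\big)
=\pi\int e^{i\tau r}e^{-(r^2+r)/2}\,d\mu(r).$$
On the left stand Fourier transforms of positive measures supported in the
spectrum of $\log\D_\varphi$. By L\'evy's continuity theorem they converge weakly
to a measure with the same support as $\mu$.
\end{proof}

\noindent{\it Proof of Theorem \ref{type}.}
Let $S(\cN)$ be the intersection of the spectra of all the $\D_\varphi$. By Connes
\cite{Con}, if the factor $\cN$ is not of type III$_1$, then
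$\log(S(\cN)\setminus\{0\})\subset(2\pi/\tau_0)\bZ$ for some $\tau_0>0$. In that
case Lemma \ref{Connes} gives $\|\D^{il\tau_0}\xi_n-\xi_n\|\to0$ for every
$l\in\bZ$. By Theorem \ref{BWthm}(i),
$$\liminf_n\|f_n^{l\tau_0}\xi_n\|\ge c',\qquad l\in\bZ .$$

The boosts multiply $h\pm k$ by $e^{\mp v}$. So infinitely many of the functions
$f^{l\tau_0}$ have mutually disjoint supports. This contradicts the boundedness of
$\xi_n$.

Hence $\cN$, and with it the factor $\cM$, is of type III$_1$. By construction
$\cM$ is hyperfinite, and there is only one such factor with separable predual
\cite{Haa}. \hfill$\Box$

\section{The Heisenberg and Potts Chains}

\subsection{Random-Cluster Input}
Both examples are represented by the planar random-cluster model with cluster
weight $q\ge1$; see \cite{Gri} for the standard facts. We use the following
results.
\begin{itemize}
\item[(F1)] For $p<p_c$, and for $p=p_c$ if $q\le4$, the free and wired measures
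coincide and have no infinite cluster \cite{DST,Gri}.
\item[(F2)] For $p=p_c$ and $q\le4$, a large annulus of radii $r$ and $2r$
contains an open circuit around its hole with probability at least $c>0$, whatever
the boundary condition. The same holds for dual circuits \cite{DST}.
\item[(F3)] For $p=p_c$ and $q\le4$, let $\pi(n)$ be the probability that the
origin is connected to distance $n$. Up to constants, $\pi(n)$ is unchanged by
boundary conditions at distance $2n$. Two points at distance $n$ are connected
with probability $\asymp\pi(n)^2$. Moreover
$c\,r/n\le\pi(n)/\pi(r)\le C(r/n)^c$ for $r\le n$. These are standard consequences
of (F2); see \cite{DM}.
\end{itemize}

In both examples, the contraction of $w$ on an $M\times L$ torus equals the
random-cluster partition function $Z(M,L)$, up to a factor $C^{ML}$ and a bounded
factor. Closing one row of edges cuts the torus into a cylinder.

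\begin{Lemma}\label{third}
In this situation, {\rm(F1)} implies {\rm(V)}.
\end{Lemma}
\begin{proof}
Let $M$ be even. Let $\pi_1$ and $\pi_2$ be the probabilities that a given row is
closed on the tori of height $M$ and $2M$. On the latter torus, let $\pi_3$ be the
conditional probability that the opposite row is closed too. Two closed rows leave
two copies of the cut torus of height $M$, so
$$Z(2M,L)\,\pi_2\pi_3=\big(Z(M,L)\,\pi_1\big)^2 .$$

Write each $\pi_i$ as a product of conditional probabilities by closing the edges
of the row in order. All but $O(M)$ of the factors lie between the corresponding
probabilities in a box of radius $M/4$ with wired and with free boundary condition.
The gap between these two bounds is at most the wired probability that the central
edge is connected to the boundary. By (F1) it tends to zero as $M\to\infty$. All
factors are bounded below by finite energy.

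Hence $L^{-1}\log(\pi_2\pi_3/\pi_1^2)\to0$ as $L\to\infty$ and then $M\to\infty$.
This says that $2\sg(M)-\sg(2M)\to0$. Since $\sg$ has a finite limit, the limit is
zero.
\end{proof}

\subsection{The Heisenberg Antiferromagnet}
\begin{Thm}\label{Heis}
As $L\to\infty$ in $4\bN$, the ground states of
$\sum_s\mathbf S_s\cdot\mathbf S_{s+1}$ for spin $\frac12$ on a ring of length $L$
converge to a pure state. This state satisfies Haag duality and the conclusions of
Theorem {\rm\ref{BWthm}}, with $H$ and $P$ defined by the six-vertex transfer
matrix and the shift. Its half-chain algebra is the hyperfinite factor of type
{\rm III}$_1$.
\end{Thm}
\begin{proof}
Rotate every second spin by $\pi$ about the $2$-axis. This changes neither $\cM$
nor $\D$. The Hamiltonian becomes a constant minus
$\frac12\sum_s|\iota\rangle\langle\iota|_{s,s+1}$, where
$\iota=e_1\otimes e_1+e_2\otimes e_2$. Take $d=2$ and, with the legs in cyclic
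order,
$$w_{i_1i_2i_3i_4}=\delta_{i_1i_2}\delta_{i_3i_4}+\delta_{i_1i_4}\delta_{i_2i_3}.$$
Assumption (I) is clear. Call the two values of an index the {\it colours} $\pm1$.
Reading them as arrows, with alternating conventions, turns $w$ into the six-vertex
model with $a=b=1$ and $c=2$.

\smallskip\noindent{\it Assumption {\rm(II)}.}
The following is classical \cite{Bax,DGHMT}. The matrix $T_L^2$ preserves the
alternating sum of the colours. In the sector where this sum vanishes it has a
unique leading eigenvector $\psi_L$. This vector has positive entries and is the
unique ground state of the Hamiltonian.

In the operator picture $T_L$ is the completely positive map
$X\mapsto\sum B^{\alpha\beta}XB^{\alpha\beta*}$, where the $B^{\alpha\beta}$ are
half-rows. Its norm is therefore attained at some $X\ge0$. A non-zero diagonal
entry of $X$ is a mirror symmetric colouring, and such a colouring has vanishing
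alternating sum. So $\psi_L$ has the eigenvalue $\lambda_L$. It is the normalized
limit of $T_L^{2M}\iota^{\otimes L/2}$, and hence positive as an operator.

\smallskip\noindent{\it Assumptions {\rm(III--V)}.}
Expanding each $w$ into its two pairings gives loops of weight $2$. This is the
loop representation of the critical random-cluster model with $q=4$, for which our
lattice is the medial lattice \cite{Bax,AN}. The expectation of a product of
inserted matrices is the mean of a bounded function of the loops through them: each
loop contributes half the trace of the matrices met along it.

By (F1) and self-duality, all loops are finite. So these expectations converge
along any exhaustion with planar boundary pairings, and the limit is clustering and
invariant under all lattice symmetries. This applies to the cylinders defining
$\ev\cdot_L$. It also applies to centred squares with consecutive boundary legs
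paired. Such squares are positive for $\th_d$, because $w$, read as a matrix across
a diagonal, is $1+|\iota\rangle\langle\iota|\ge0$. This proves (III) and (IV).

On a torus, Euler's formula identifies the loop sum with $Z(M,L)$ up to the factors
allowed above. So (V) follows from Lemma \ref{third}.

\smallskip\noindent{\it Assumption {\rm(VI)}.}
The number of loops crossing an annulus of radii $r$ and $2r$ has exponential
tails, uniformly in $r$. To see this, explore the open clusters of the annulus
which meet its inner boundary, one at a time. The unexplored part is dominated by
the wired measure. By (F2), it contains a further crossing cluster with probability
at most $1-c$. Each crossing cluster is bordered by at most two crossing strands.

Let $c_s={\rm diag}(1,-1)$ at the site $s$. For an integer $\ell\ge6$ put
$$a_n=\sum_{n<s<\ell n}(-1)^{\lfloor s\rfloor}c_s .$$
Given the loops, their colours are independent and uniform. Oriented with the open
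cluster on their left, loops cross consecutive edges of a row in alternating
directions. Hence $F_n$ is a sum of independent signs, one for each loop separating
the endpoints of a segment. The same holds for the reflections and translates of
$F_n$.

It follows that $\|F_n\|_4^4$ is at most three times the second moment of the
number of loops meeting at least two of the four reflected segments. These segments
are at mutual distance at least $2n$. So the moment is bounded by a constant
depending only on $\ell$.

Next consider $\Gamma_{F_n}(n)$. Each of the two segments involved has one endpoint
within distance $3n$ of the origin, and the other beyond distance $\ell n$. Up to a
common sign, a loop contributes as follows.
\begin{itemize}
\item It contributes $+1$ if it surrounds just the two near endpoints, or just the
two far ones.
\item It contributes $-1$ if it surrounds just the near endpoint of one segment and
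the far endpoint of the other.
\item Otherwise it contributes $0$.
\end{itemize}
By (F2), the expected number of loops of the first kind is at least $c\log\ell-C$.
Loops of the second kind cross the annulus of radii $3n$ and $6n$, so their
expected number is bounded independently of $\ell$. Fix $\ell$ so that
$|\Gamma_{F_n}(n)|\ge1$ for all large $n$.

Finally, $|\Gamma_{F_n}(Kn)|$ is at most the expected number of loops meeting two
segments at distance at least $Kn$. By (F2) and the tail bound, this is less than
$\frac12$ for large $K$, uniformly in $n$. So (VI) holds, and Theorems \ref{J},
\ref{BWthm} and \ref{type} apply.
\end{proof}

\subsection{The Potts Models}
Let $d=q\ge2$ and $\beta>0$. The matrix $(e^{\beta\delta_{\sigma\sigma'}})$ has a
positive definite square root $C$ with positive entries. Put
$$w_{i_1i_2i_3i_4}=\sum_\sigma C_{i_1\sigma}C_{i_2\sigma}C_{i_3\sigma}C_{i_4\sigma}.$$
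Then $T_L$ is the symmetrized row transfer matrix of the $q$-state Potts model. Let
$\psi_L$ be its Perron--Frobenius vector.

\begin{Thm}
Assumptions {\rm(I--V)} hold for $\beta<\beta_c$, and for $\beta=\beta_c$ if
$q\le4$. In the latter case $\cM$ is the hyperfinite factor of type {\rm III}$_1$.
\end{Thm}
\begin{proof}
Assumption (I) is clear. The vector $\psi_L$ is a limit of iterates of the constant
vector under a completely positive map, which gives (II).

An insertion multiplies the Boltzmann weight by a local function of the spins. By
(F1) the Gibbs measure is unique, hence symmetric and clustering. It is positive
for reflections in diagonals through sites, because no bond crosses such a
diagonal. This gives (III) and (IV), and (V) follows from Lemma \ref{third}.

Now let $\beta=\beta_c$ and $q\le4$. Multiplication by a function $u$ of the spin
at a vertex is the insertion $CuC^{-1}$ on its lower leg. Take
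$$F_n=\pi(n)^{-1}(\delta_{\sigma_v,1}-1/q),\qquad v=(n+\tfrac12,n+\tfrac12).$$
The four-point function in $\|F_n\|_4^4$ receives a contribution only if each of
the four points is connected to another. So $\|F_n\|_4\le C$ by (F3). Also by (F3),
$\Gamma_{F_n}(n)\ge c$ and $\Gamma_{F_n}(Kn)\le CK^{-2c}$. Thus (VI) holds for
large $K$.
\end{proof}

\noindent{\bf Remarks Concluding Chapter 6}\\[4pt]
For $q\ge3$ and $\beta<\beta_c$ the Potts model is not exactly solved. Theorem
\ref{BWthm} applies to any sequence of such models with $\beta_n\to\beta_c$.

At $\beta_c$, with $q\le4$, the magnetization is a scaling field in the sense of
Theorem \ref{BWthm}(ii). Let $F$ be the sum of the four rotations of
$\delta_{\sigma_v,1}-1/q$, $v=(\frac12,\frac12)$. A column of $k$ copies of $F$ at
spacing $2m$ contributes only if every copy is connected to distance $m/2$. By (F3)
this has probability at most $(C\pi(m))^k$. Iterating the Schwarz inequality gives
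$\|I_F^m\|\le C'\pi(m)$. So $F/\pi(n)$ is a scaling field of order $1$, invariant
under $R$.

\end{document}
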